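\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\lam}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\var}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ein}{Ein}
\DeclareMathOperator{\Hess}{Hess}

\title[Constant $Q$ and $T$ curvatures on manifolds with boundary]{Conformal Metrics on Compact Manifolds with Constant $Q$-Curvature, Constant $T$-Curvature, and Minimal Boundary}
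\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the fourth-order boundary Yamabe problem in dimensions at least five: given constants $Q_0,T_0\ge0$, not both zero, find a conformal metric with minimal boundary, $Q$-curvature $Q_0$ and $T$-curvature $T_0$. For compact manifolds with umbilic boundary and positive Yamabe constant we give a complete answer. The problem is solvable, for one such pair or for all of them, exactly when the Paneitz energy is positive definite. For non-umbilic boundaries we solve it in dimensions at least seven, assuming positivity of the energy and a maximum principle.

Both results follow from a strict inequality of Aubin--Schoen type. When $T_0>0$ the model metric on the ball is not Einstein, and in general no formula for it is known. The main step is to show that the second variation of the energy at this metric, in the directions that change the conformal structure, is nevertheless negative.
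\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}
Escobar \cite{E1,E2} posed two versions of the Yamabe problem on a compact manifold with boundary. One asks for constant scalar curvature and minimal boundary, the other for zero scalar curvature and constant mean curvature. Han and Li \cite{HL} studied the family of problems that joins them. In each case the solutions on the ball determine an energy threshold, and one tries to show that every other conformal class lies strictly below it. The known proofs of this inequality rely on the fact that the solutions on the ball have constant sectional curvature; see also Marques \cite{Ma} and Brendle--Chen \cite{BC}.

On closed manifolds of dimension at least five, the corresponding problem for $Q$-curvature was solved by Gursky and Malchiodi \cite{GM} when $R\ge0$, $Q\ge0$ and $Q\not\equiv0$. They built on the local test functions of Esposito--Robert \cite{ER} and the positive mass theorem of Humbert--Raulot \cite{HR}. Hang and Yang \cite{HY1,HY2} replaced $R\geq 0$ by positivity of the Yamabe constant. Recently Li \cite{Li} proved that a conformal class contains a metric with $R>0$ and $Q>0$ if and only if its Yamabe constant and Paneitz operator are positive; see also Hang \cite{Ha}.

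In the presence of a boundary, $Q$ is paired with the third-order $T$-curvature. In dimension four this curvature is due to Chang and Qing \cite{CQ}, and existence theorems were proved by Ndiaye \cite{N1,N2}. In higher dimensions Case \cite{C} found the conformally invariant energy and formulated the problem of minimizing it. He solved the $Q$-flat problem on the hemisphere (see also Ache--Chang \cite{AC}) and left general manifolds aside. Sun, Wang and Zhang \cite{SWZ} then classified the conformal metrics on the ball with minimal boundary and positive constant $Q$ and $T$. These metrics are rotationally symmetric, but they are not Einstein, and they are described only through a fourth-order ordinary differential equation.

That classification identifies the threshold. Our purpose is to prove the existence theorem that it calls for. We know of no earlier general existence result for this problem in dimension five or higher, even when one of the two constants is zero.

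\subsection{Main results}
Let $(X^{n+1},g)$, $n\ge4$, be a smooth compact connected manifold with nonempty boundary $M$. After a conformal change we may assume, and always do, that the mean curvature $H_g$ vanishes. Put
\[
N=n+1,\qquad a=\frac{n-3}{2},\qquad p=\frac Na,\qquad q=\frac na .
\]
Fix $(Q_0,T_0)\in[0,\infty)^2\setminus\{(0,0)\}$. The metric $u^{2/a}g$ has $Q=Q_0$, $H=0$ and $T=T_0$ precisely when $u>0$ solves
\begin{equation}\label{BVP}
\left\{\begin{aligned}
&Pu=aQ_0u^{p-1}&&\text{in }X,\\
&\pa_\nu u=0,\quad Bu=aT_0u^{q-1}&&\text{on }M.
\end{aligned}\right.
\end{equation}
Here $P$ is the Paneitz operator and $B$ is its third-order boundary operator; both are recalled in Section \ref{sec:2}. The \emph{Paneitz energy} $E(u)=\int_XuPu+\oint_MuBu$ extends to a quadratic form on
\[
\cH=\{u\in H^2(X):\pa_\nu u=0\}.
\]
Its positivity is a conformally invariant condition. So is positivity of the Yamabe constant, which means that the conformal Laplacian of $g$ has positive first Neumann eigenvalue.

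\begin{thm}\label{thm:A}
Let $n\ge4$. Suppose that $M$ is umbilic and the Yamabe constant is positive. The following are equivalent.
\begin{enumerate}
\item[(i)] $E$ is positive definite on $\cH$.
\item[(ii)] Some conformal metric has $H=0$, $Q\ge0$ and $T\ge0$, with $Q$ and $T$ not both identically zero.
\item[(iii)] For every $(Q_0,T_0)\in[0,\infty)^2\setminus\{(0,0)\}$ there is a smooth conformal metric with $H=0$, $Q=Q_0$ and $T=T_0$.
\end{enumerate}
Every metric as in \textup{(ii)} or \textup{(iii)} has positive scalar curvature.
\end{thm}

No condition on the Weyl tensor is imposed. Even for $T_0=0$ the theorem does not follow from the closed case by doubling, because the doubled metric is only $C^{2,1}$ in general.

For non-umbilic boundaries we assume the following conformally invariant property.
\begin{enumerate}
\item[(P)] $E$ is positive definite on $\cH$, and every smooth $u\in\cH\setminus\{0\}$ with $Pu\ge0$ and $Bu\ge0$ is positive on $X$.
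\end{enumerate}

\begin{thm}\label{thm:B}
Let $n\ge6$. If $M$ is not umbilic and \textup{(P)} holds, then conclusion \textup{(iii)} of Theorem \ref{thm:A} holds.
\end{thm}

Property (P) holds in the situation of Theorem \ref{thm:A}(i), and it persists under all small perturbations of such metrics, umbilic or not; see Proposition \ref{prop:MP} and Lemma \ref{lem:open}.

The solutions we find have least energy. Set
\[
I_g(u)=\frac12E(u)-\frac{aQ_0}{p}\int_X|u|^p-\frac{aT_0}{q}\oint_M|u|^q,\qquad
c(g)=\inf_{u\in\cH\setminus\{0\}}\ \sup_{s\ge0}I_g(su).
\]
The number $c(g)$ is a conformal invariant. Let $c_*$ be its value for the hemisphere. The next theorem is the core of the paper. It makes no assumption on the Paneitz operator.

\begin{thm}\label{thm:C}
Suppose that either
\begin{enumerate}
\item[(a)] $n\geq4$, $M$ is umbilic, the Yamabe constant is positive, and $(X,g)$ is not conformally equivalent to the hemisphere; or
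\item[(b)] $n\ge6$ and $M$ is not umbilic.
\end{enumerate}
Then $c(g)<c_*$ for every $(Q_0,T_0)\in[0,\infty)^2\setminus\{(0,0)\}$.
\end{thm}

The choice $Q_0=0$ gives a solution of the extremal problem in \cite{C}.

\begin{cor}\label{cor:Case}
In the situation of Theorem \ref{thm:A}\textup{(i)} or of Theorem \ref{thm:B}, the invariant $Y_{4,1}=\inf\{E(u):u\in\cH,\ \oint_M|u|^q=1\}$ is attained by a smooth positive function.
\end{cor}

\begin{rem}
We do not treat negative constants, or non-umbilic boundaries when $n=4,5$. In Theorem \ref{thm:B}, (P) is a hypothesis, and we do not derive it from curvature conditions.
\end{rem}

\subsection{Geometric remarks and organization}
Let $g_*$ be the least energy metric on the ball. If it is concentrated at a point of $M$, the leading change in energy is either a global mass term or the second variation at $g_*$ in the direction of a Taylor polynomial of $g$. This way of viewing test functions comes from the second-order theory \cite{Br,Ma,BC}. There the sign of the second variation is obtained from the Einstein condition. For the total $Q$-curvature at the round sphere, see M\o ller--\O rsted \cite{MO}.

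We determine the sign without solving for $g_*$. First we write the total curvature $\int Q+\oint T$ in terms of $\int R^2$, $\int|W|^2$ and the Gauss--Bonnet functional. The boundary term contributed by $T$ agrees to second order with the natural boundary term of the latter. The second variation then takes a simple form along the foliation by concentric spheres. Similar forms, and their splitting into scalar, vector and tensor modes, are familiar in cosmological perturbation theory \cite{KYY}. Only the scalar modes are difficult. For them, the linearized equation $T=T_0$ is exactly the condition that permits a change of gauge, tangent to the boundary, after which the second variation is minus a sum of squares.

Section \ref{sec:2} collects the formulas we need. Section \ref{sec:3} proves the maximum principle. Section \ref{sec:4} produces solutions below the threshold, and the model metric itself. Section \ref{sec:5} contains the second variation. The test functions are constructed in Section \ref{sec:6}, where the main theorems are proved. Appendix \ref{app} contains three technical lemmas.

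\medskip
\noindent\textbf{Notation.}
\begin{itemize}
\item $W$ is the Weyl tensor, $\Ein=\Ric-\frac R2g$, $J=\frac R{2n}$, and $A=\frac1{n-1}(\Ric-Jg)$.
\item $\nu$ is the outward unit normal, $\pi=\nabla\nu|_{TM}$ and $H=\tr\pi$. Bars refer to the metric induced on a hypersurface.
\item $\int$ and $\oint$ denote integrals over the manifold and over its boundary.
\item Points of $\R^N_+$ are written $z=(x,t)$, and $\langle z\rangle=(1+|z|^2)^{1/2}$. Note that $N=2a+4$.
\end{itemize}

\section{Preliminaries}\label{sec:2}

\subsection{Conformal boundary operators and the energy}
When $H=0$ and $\pa_\nu u=0$, the operators and curvatures of \cite{C} are
\begin{align*}
Pu&=\Delta^2u+\operatorname{div}\big((4A-(n-1)Jg)\nabla u\big)+aQu,& Q&=-\Delta J-2|A|^2+\tfrac N2J^2,\\
Bu&=-\pa_\nu\Delta u+\tfrac4{n-1}\langle\pi,\bar\nabla^2u\rangle+aTu,& T&=\pa_\nu J-\tfrac4{n-1}\langle\pi,\bar A\rangle .
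\end{align*}
In \cite{SWZ}, $B$ and $T$ are called $\mathscr B^3_3$ and $\mathscr T^3_3$. The boundary problem $(P,\pa_\nu,B)$ satisfies the complementing condition \cite[Lemma 2.1]{SWZ}. By \cite[Theorem 1.1]{C} it is symmetric and conformally covariant. In particular $I_{v^{2/a}g}(u)=I_g(uv)$ for smooth positive $v\in\cH$. Integration by parts gives
\begin{equation}\label{energy}
\begin{aligned}
E(u)={}&\int\Big[(\Delta u)^2-4A(\nabla u,\nabla u)+(n-1)J|\nabla u|^2-aJ\Delta(u^2)\Big]\\
&+a\int\Big(\frac N2J^2-2|A|^2\Big)u^2-\frac4{n-1}\oint\Big[\pi(\bar\nabla u,\bar\nabla u)+a\langle\pi,\bar A\rangle u^2\Big].
\end{aligned}
\end{equation}
In coordinates, each interior term carries four derivatives in total and each boundary term three. Neither $g$ nor $u$ is differentiated more than twice.

The form $E(u)-\int(\Delta u)^2$ is weakly continuous on $\cH$, and $\|\Delta u\|_2+\|u\|_2$ is an equivalent norm. Hence $E$ is coercive whenever it is positive definite. Since $N\ge5$, smooth functions vanishing near a given point are dense in $\cH$. We may therefore use conformal changes that send a point to infinity.

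\subsection{The Gauss--Bonnet functional}
With generalized Kronecker symbols, define
\[
\mathcal L(g)=\int\big(|\Rm|^2-4|\Ric|^2+R^2\big)+2\oint\delta^{i_1i_2i_3}_{j_1j_2j_3}\pi^{j_1}_{i_1}\Big(\bar R^{j_2j_3}_{i_2i_3}-\frac23\pi^{j_2}_{i_2}\pi^{j_3}_{i_3}\Big).
\]
The interior integrand equals $|W|^2+4(n-1)(n-2)(J^2-|A|^2)$. When $H=0$, the boundary integrand is $-8(n-2)\langle\pi,\bar A\rangle$ plus a cubic form in $\pi$. The first variation in a direction $h$ is (see \cite{My,Da})
\begin{gather}
\mathcal L'(h)=-\int\langle\mathsf L,h\rangle-\oint\langle\mathsf M,h\rangle,\label{GB}\\
\mathsf L^i_j=-\frac18\delta^{i\,i_1i_2i_3i_4}_{j\,j_1j_2j_3j_4}R^{j_1j_2}_{i_1i_2}R^{j_3j_4}_{i_3i_4},\qquad
\mathsf M^i_j=-\delta^{i\,i_1i_2i_3}_{j\,j_1j_2j_3}\pi^{j_1}_{i_1}\Big(\bar R^{j_2j_3}_{i_2i_3}-\frac23\pi^{j_2}_{i_2}\pi^{j_3}_{i_3}\Big).\notag
\end{gather}
For a fixed function $\lam$, the first variation of $\int\lam R+2\oint\lam H$ is
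\begin{equation}\label{EH}
-\int\langle\lam\Ein-\nabla^2\lam+(\Delta\lam)g,h\rangle-\oint\langle\lam(\pi-H\bar g)-(\pa_\nu\lam)\bar g,h\rangle .
\end{equation}

\section{The maximum principle}\label{sec:3}
In this section $M$ is umbilic, so that $\pi=0$ and $T=\pa_\nu J$, and the Yamabe constant is positive. We adapt the parametrix of Hang and Yang \cite{HY1}.

\begin{lem}\label{lem:param}
For each interior point $x$ there are functions $u_x$ and $\Gamma(x,\cdot)\ge0$, smooth on $X\setminus\{x\}$, with the following properties.
\begin{enumerate}
\item[(1)] $\pa_\nu u_x=0$, $-\Delta u_x+aJu_x\ge0$, and $u_x\ge c_0$ with $c_0>0$ independent of $x$.
\item[(2)] With $r=d(x,\cdot)$, we have $|\nabla^iu_x|\le Cr^{4-N-i}$ for $i\le2$ and $\Gamma(x,\cdot)\le Cr^{1-N}$, locally uniformly in $x$.
\item[(3)] Writing $\Gamma\varphi(x)=\int\Gamma(x,\cdot)\varphi$, every smooth $\varphi\in\cH$ satisfies
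\begin{equation}\label{rep}
\varphi(x)-\Gamma\varphi(x)=\int u_xP\varphi+\oint u_xB\varphi .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
The double of $X$ carries a $C^{2,1}$ metric and a reflection $\iota$. Its conformal Laplacian is positive, because the first eigenfunction is even. Let $G_x$ be its Green function, normalized by $G_x=r^{2-N}(1+O(r))$; this expansion may be differentiated. The function $G_x$ has a positive lower bound independent of $x$ and is $C^2$ across $M$. It is smooth up to $M$ from either side, since its even and odd parts are Neumann and Dirichlet Green functions.

Put $F=G_x^{a/(a+1)}$. The metric $\hat g=F^{2/a}g$ is scalar-flat, so $Q_{\hat g}=-2|A_{\hat g}|^2$. On each half, away from $x$, this gives
\[
-\Delta F+aJF=\frac{|\nabla F|^2}{aF},\qquad PF=aQ_{\hat g}F^{p-1}\le0 .
\]
Let $u_x=c_N(F+F\circ\iota)|_X$, where $c_Nr^{4-N}$ is the fundamental solution of $\Delta^2$. Let $\Gamma(x,\cdot)=-Pu_x$ on $X\setminus\{x\}$. Then (1) and (2) hold. Near $M$, the function $-\Delta u_x+aJu_x$ is the restriction of an even $C^1$ function. Hence $Bu_x=\pa_\nu(-\Delta u_x+aJu_x)=0$, and Green's formula gives \eqref{rep}.
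\end{proof}

\begin{lem}\label{lem:super}
Suppose that $w\ge0$ is integrable and $w-\Gamma w\ge c>0$ almost everywhere. Then every smooth $\varphi$ with $\varphi-\Gamma\varphi\ge0$ is nonnegative.
\end{lem}

\begin{proof}
Since $w\ge c$, there is a least $s\ge0$ with $\varphi+sw\ge0$ almost everywhere. Then $\varphi+sw\ge\Gamma(\varphi+sw)+sc\ge sc$. If $s>0$, this gives $\varphi+sw\ge-\var\varphi$ for some $\var>0$, so $s$ can be replaced by $s/(1+\var)$. Thus $s=0$.
\end{proof}

The closed counterparts of the next statements are in \cite{GM,HY1,Li,Ha}.

\begin{prop}\label{prop:MP}
\textup{(1)} If $E$ is positive definite, then \textup{(P)} holds.

\textup{(2)} If $Q\ge0$ and $T\ge0$ are not both identically zero, then $J>0$ and $E$ is positive definite.
\end{prop}

\begin{proof}
(1) Let $w$ minimize $\frac12E(w)-\int w$ over the nonnegative functions in $\cH$. Then $E(w,v)\ge\int v$ for all nonnegative $v\in\cH$. Take a smooth $f\ge0$ supported in the interior, and put $v=\int f(x)u_x\,dx\in\cH$. By \eqref{rep}, $E(\varphi,v)=\int f(\varphi-\Gamma\varphi)$ for smooth $\varphi\in\cH$. This extends to all of $\cH$, because $\int f(x)\Gamma(x,\cdot)\,dx$ is bounded. Hence
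\[
\int f(w-\Gamma w)\ge\int v\ge c_0\int f,
\]
and Lemma \ref{lem:super} applies. If $P\varphi\ge0$ and $B\varphi\ge0$, that lemma and \eqref{rep} give first $\varphi\ge0$ and then
\begin{equation}\label{lower}
\varphi\ge c_0\Big(\int P\varphi+\oint B\varphi\Big).
\end{equation}
The right side is positive unless $\varphi=0$.

(2) By \eqref{rep}, Lemma \ref{lem:super} applies with $w=1$. In particular $(P,\pa_\nu,B)$ has trivial kernel and is invertible. For $f$ as above, solve $P\varphi=-\Delta f+aJf$, $\pa_\nu\varphi=B\varphi=0$. Then $(\varphi-\Gamma\varphi)(x)=\int f(-\Delta+aJ)u_x\ge0$, so $\varphi\ge0$. Therefore
\[
a\int Jf=E(\varphi,1)=a\int Q\varphi+a\oint T\varphi\ge0,
\]
which shows that $J\ge0$. We also have
\begin{equation}\label{Jineq}
2|A|^2\le-\Delta J+\tfrac N2J^2,\qquad\pa_\nu J\ge0 .
\end{equation}
By the strong maximum principle and Hopf's lemma, $J>0$ on $X$ or $J\equiv0$. The latter would force $Q\equiv0$ and $T\equiv0$.

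For the energy we argue as in \cite{GM}. Multiply \eqref{Jineq} by $|\nabla u|^2/J$ and integrate by parts. The boundary term has a favorable sign, and we obtain
\[
4\int A(\nabla u,\nabla u)\le\int\Big(\frac{2|A|^2}{J}+2J\Big)|\nabla u|^2\le\int|\nabla^2u|^2+\Big(\frac N2+2\Big)\int J|\nabla u|^2 .
\]
Since $\pi=0$ and $\pa_\nu u=0$, Bochner's formula has no boundary term. It gives $\int A(\nabla u,\nabla u)\le\frac1{N+2}\int(\Delta u)^2+\frac12\int J|\nabla u|^2$. Consequently
\[
E(u)\ge\int\Big[\frac{N-2}{N+2}(\Delta u)^2+(N-4)J|\nabla u|^2+aQu^2\Big]+a\oint Tu^2,
\]
and this is positive for $u\neq0$.
\end{proof}

\section{Construction of least energy solutions}\label{sec:4}
By Proposition \ref{prop:MP}, the hemisphere satisfies (P). In particular $c_*>0$.

\begin{prop}\label{prop:exist}
Assume \textup{(P)}. If $c(g)<c_*$, or if $(X,g)$ is the hemisphere, then \eqref{BVP} has a smooth positive solution with $I_g(u)=c(g)$.
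\end{prop}

\begin{proof}
The mountain pass theorem gives a bounded sequence $u_i\in\cH$ with $I_g'(u_i)\to0$ and $I_g(u_i)\to c'\in(0,c(g)]$. Introduce the measures
\[
\mu_i=aQ_0|u_i|^p\,dv,\qquad \mu_i'=aT_0|u_i|^q\,d\sigma .
\]
In the case of the hemisphere, identify $X$ conformally with the unit ball. The M\"obius group preserves $E$ and $I_g$, so by Hersch's degree argument we may assume that $\mu_i+\mu_i'$ has its center of mass at the origin. Pass to weak limits $u,\mu,\mu'$.

\emph{Step 1: $u\neq0$.} Suppose that $u=0$. Testing $I_g'(u_i)$ with $\zeta u_i$, where $\pa_\nu\zeta=0$, shows that $(\Delta u_i)^2dv\rightharpoonup\mu+\mu'$. By the Sobolev and trace inequalities and Lions' lemma \cite{Lio}, $\mu$ and $\mu'$ are purely atomic. Writing $\mu_x,\mu_x'$ for their masses at an atom $x$ of $\mu+\mu'$, we have
\[
c'=\sum_xe_x,\qquad e_x=\Big(\frac12-\frac1p\Big)\mu_x+\Big(\frac12-\frac1q\Big)\mu_x'
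=\sup_{s\geq 0}\Big[\frac{s^2}2(\mu_x+\mu_x')-\frac{s^p}p\mu_x-\frac{s^q}q\mu_x'\Big].
\]
If $x\in M$, cut off $u_i$ radially in Fermi coordinates at $x$ and use it as a competitor on $\R^N_+$. Letting $i\to\infty$ and then shrinking the support gives $e_x\ge c_*$. If $x$ is interior, the same argument bounds $e_x$ below by the corresponding level on $\R^N$. That level is attained by a radial Sobolev extremal, whose restriction to $\R^N_+$ is a competitor for $c_*$. So $e_x\ge2c_*$ in this case. This is impossible if $c(g)<c_*$. On the hemisphere it leaves a single atom on the boundary, contrary to the normalization.

Thus $u$ is a nonzero critical point. By lower semicontinuity of the Lebesgue norms, $c(g)\le\sup_sI_g(su)=I_g(u)\le c'$. Hence $I_g(u)=c(g)$. By Lemma \ref{lem:reg}, $u$ is continuous.

\emph{Step 2: positivity.} Let $v\in\cH$ solve $Pv=aQ_0|u|^{p-1}$, $Bv=aT_0|u|^{q-1}$ weakly. Approximating continuous data from below by smooth data, we see from (P) that each of $v\pm u$ is either zero or positive. Suppose both are positive. Put $\mathsf a=aQ_0\int|u|^p$ and $\mathsf b=aT_0\oint|u|^q$. Since $v>|u|$, we have $E(v)>\mathsf a+\mathsf b$. Young's inequality
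\[
\frac{(sv)^p}p\ge s^2v|u|^{p-1}-\frac{s^{p'}}{p'}|u|^p,\qquad p'=\frac p{p-1},
\]
and its analogue for $q$ give
\[
I_g(sv)\le-\frac{s^2}2E(v)+\frac{s^{p'}}{p'}\mathsf a+\frac{s^{q'}}{q'}\mathsf b .
\]
With $\mathsf a+\mathsf b$ in place of $E(v)$, the right side is largest at $s=1$, where it equals $I_g(u)$. Hence $\sup_sI_g(sv)<c(g)$, a contradiction. Therefore $u=\pm v$, and $v>0$ is the required solution. It is smooth by Lemma \ref{lem:reg}.
\end{proof}

Apply the proposition to the hemisphere. When $Q_0>0$, \cite[Theorem 1.1]{SWZ} states, in particular, that a smooth conformal metric on the closed ball with $H=0$, constant $Q>0$ and constant $T\ge0$ is rotationally symmetric after a M\"obius transformation. When $Q_0=0$, our solution attains $Y_{4,1}$. By \cite[Theorem 1.6]{C} its boundary value is then constant after a M\"obius transformation, and uniqueness for the Dirichlet problem makes it radial. In either case we obtain a smooth metric
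\[
g_*=d\rho^2+\phi(\rho)^2g_{\Sn},\qquad0\le\rho\le\rho_0,\qquad\dot\phi(\rho_0)=0,
\]
on the ball, with $Q=Q_0$, $T=T_0$ and $I_{g_*}(1)=c_*$. We call it the \emph{model metric}.

\section{The second variation at the model metric}\label{sec:5}

\subsection{Geometry of the model}
Dots denote $\rho$-derivatives. Put
\[
\theta=\frac{\dot\phi}{\phi},\qquad K=\frac{1-\dot\phi^2}{\phi^2},\qquad D=-\frac{\ddot\phi}\phi-K,\qquad\lam=J_{g_*}=D+\frac N2K .
\]
The tangential and radial sectional curvatures are $K$ and $K+D$, and
\begin{equation}\label{kin}
\dot\theta=-D-\phi^{-2},\qquad\dot K=2\theta D,\qquad\dot\lam=\dot D+N\theta D,\qquad\dot\lam(\rho_0)=T_0 .
\end{equation}
We shall also use
\[
\alpha=\frac n{(n-1)(n-2)(n-3)},\quad\beta=\frac{2n}{n-1},\quad
\cG=\lam+\beta K,\quad\cF=\cG+\frac{2\beta D}{n-2}.
\]

For metrics $g$ on the ball with minimal boundary, let $\cA(g)=\frac{2n}{a^2}I_g(1)$. Regard $\lam$ as a fixed function. Since $\frac N2J^2-2|A|^2=aJ^2+2(J^2-|A|^2)$, formula \eqref{energy} gives
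\begin{equation}\label{split}
\begin{gathered}
\cA(g)=n\int(J-\lam)^2+\mathcal S(g)-\alpha\int|W|^2+\oint O(|\pi|^3),\\
\mathcal S(g)=\int\Big(\lam R-n\lam^2-\frac{2n}NQ_0\Big)+\alpha\mathcal L(g)-2T_0\oint1 .
\end{gathered}
\end{equation}
By \eqref{GB} and \eqref{EH}, variations that preserve $H=0$ satisfy
\begin{equation}\label{first}
\begin{gathered}
\mathcal S'(h)=-\int\langle\Theta,h\rangle-\oint\langle\Pi,h\rangle,\qquad
\Pi=\lam\pi+(T_0-\pa_\nu\lam)\bar g+\alpha\mathsf M,\\
\Theta=\lam\Ein-\nabla^2\lam+\Big(\Delta\lam+\frac n2\lam^2+\frac nNQ_0\Big)g+\alpha\mathsf L .
\end{gathered}
\end{equation}

\begin{lem}\label{lem:crit}
At $g_*$ we have $\Theta=0$ and $\Pi=0$. Thus $g_*$ is critical for $\cA$ among all metrics with minimal boundary. Moreover,
\begin{align}
(nK-\lam)(\lam+K)&=2\theta\dot\lam+2Q_0/N,\label{bg1}\\
\ddot\lam-\theta\dot\lam&=(n-1)\cG D.\label{bg2}
\end{align}
\end{lem}

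\begin{proof}
Since $\pi=0$ and $\pa_\nu\lam=T_0$, we have $\Pi=0$. By \eqref{split}, $\cA'=\mathcal S'$ at $g_*$. Diffeomorphism invariance of $\cA$ makes $\Theta$ divergence-free, and the equation $Q=Q_0$ makes it trace-free. By rotational symmetry $\phi^N\Theta^\rho_\rho$ is then constant, and it vanishes at the center. So $\Theta=0$.

The radial and tangential eigenvalues of $\Ein$ are $-\frac{n(n-1)}2K$ and $-\frac{n(n-1)}2K-(n-1)D$. Those of $\alpha\mathsf L$ are $-\frac{n^2}2K^2$ and $-\frac{n^2}2K^2-2nKD$. The radial eigenvalue of $\Theta$ now gives \eqref{bg1}, and the difference of its two eigenvalues gives \eqref{bg2}.
\end{proof}

The following inequalities take the place of an explicit formula for $g_*$.

\begin{lem}\label{lem:model}
We have $\cF\geq\cG>0$. With $f=(n-2)\cF/\cG$,
\begin{equation}\label{bounds}
n-2\le f\le2n-2,\qquad\phi^2\dot\lam^2\le\frac{n(n+1)}3\cG^2 .
\end{equation}
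There is a bounded function $b\ge0$ with
\begin{equation}\label{ric}
D=b\dot\lam,\qquad\dot b+(n+2)\theta b+(n-1)\cG b^2\le1 .
\end{equation}
\end{lem}

\begin{proof}
Proposition \ref{prop:MP} gives $\lam>0$, so $K>0$ near the center. Wherever $|\dot\phi|\ge1$ and $\rho>0$, we have $\ddot\phi=-\phi(\lam-\frac{n-1}2K)<0$. Hence $\dot\phi$ cannot return to $1$. If it reached $-1$ it would remain at most $-1$, contrary to $\dot\phi(\rho_0)=0$. Thus $K>0$ and $\cG>0$.

By \eqref{kin} and \eqref{bg2}, the function $\psi=\dot\lam/\phi$ satisfies
\[
\dot\psi=\frac{(n-1)\cG D}\phi,\qquad D=\phi^{-N}\int_0^\rho\phi^{N+1}\psi .
\]
This is a Volterra equation with a bounded nonnegative kernel, so $\psi$ vanishes identically or has a strict constant sign. If $T_0=0$, then $\dot\lam=D=0$ and we take $b=0$. If $T_0>0$, then $\dot\lam,D>0$ on $(0,\rho_0]$. In that case $b=D/\dot\lam=O(\rho)$ satisfies \eqref{ric} with equality, by \eqref{kin} and \eqref{bg2}.

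In both cases $\ddot\phi\le0$, so $\theta\ge0$. Now \eqref{bg1} gives $\lam\le nK\le n\phi^{-2}$, and therefore $0\le D\le\frac{n-1}2K$. Hence $f=n-2+2\beta D/\cG$ lies between $n-2$ and $2n-3$. Finally, $Q_0\ge0$ gives $\ddot\lam\le\Delta\lam\le\frac N2\lam^2$. Multiplying by $\dot\lam$ and integrating, we get $\dot\lam^2\le\frac N3\lam^3\le\frac{nN}3\phi^{-2}\cG^2$.
\end{proof}

\subsection{The Hessian}
We identify symmetric tensors with endomorphisms, and scalars with multiples of the identity. Primes denote linearizations at $g_*$ in a direction $h$, and bars now refer to the spheres $\{\rho=\text{const}\}$. Let $e$ be the restriction of $h$ to these spheres and $\kappa$ the linearization of their shape operator. Put
\[
\Phi=\tfrac12h(\pa_\rho,\pa_\rho),\qquad\chi=\tfrac1n\tr\kappa,\qquad\mathring\kappa=\kappa-\chi,\qquad j=J' .
\]
Call $h$ \emph{admissible} if $\chi=0$ on the boundary. A smooth admissible $h$ is the velocity of a curve $g_s$ of metrics with minimal boundary: correct $g_*+sh$ by a conformal factor $1+O(s^2)$. By Lemma \ref{lem:crit},
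\[
\Hess(h)=\frac12\frac{d^2}{ds^2}\Big|_{s=0}\cA(g_s)
\]
depends only on $h$. The kernel of this quadratic form contains $L_Vg_*$ for every smooth vector field $V$ tangent to the boundary.

\begin{prop}\label{prop:hess}
We have $\Hess(h)=\sS(h)-\alpha\int|W'|^2$, where
\begin{equation}\label{S}
\sS(h)=\int\Big[nj^2+n(n-1)\cG\chi^2-\cG|\mathring\kappa|^2-2n\dot\lam\Phi\chi+\cG\Phi\bar R'-\frac12\cF\langle\overline{\Ein}{}',e\rangle\Big]
\end{equation}
and
\begin{equation}\label{j}
nj=\tfrac12\bar R'-n\dot\chi-nN\theta\chi+n\dot\theta\Phi-\bar\Delta\Phi .
\end{equation}
\end{prop}

\begin{proof}
By Hardy's inequality, \eqref{S} is continuous in $H^2$. Since $N\ge5$, a cutoff argument lets us assume that $h$ vanishes near the center. Adding $L_Vg_*$, with $V$ tangent to the spheres, changes none of the integrals involved and no term of \eqref{j}. So we may also assume that $h$ has no mixed components.

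It is then enough to linearize among metrics $\mathcal N^2d\rho^2+\gamma_\rho$. Let $\Sigma$ be the shape operator of the spheres. The radial curvature endomorphism is $\cR=-\mathcal N^{-1}\dot\Sigma-\Sigma^2-\mathcal N^{-1}\bar\nabla^2\mathcal N$. Let $Z$ be the Einstein tensor formed from the purely tangential components of $\Rm$. For a tangential endomorphism $C$, write $\Lambda C=C-\tr C$. Then $\Ein^\top=Z+\Lambda\cR$ and $R=2\tr\cR-2\Ein^\rho_\rho$. Using the Gauss equation, we find
\begin{gather*}
\kappa=\tfrac12\dot e-\theta\Phi,\qquad\cR'=-\dot\kappa-2\theta\kappa+\dot\theta\Phi-\bar\nabla^2\Phi,\\
Z'=\overline{\Ein}{}'-(n-2)\theta\Lambda\kappa,\qquad(\Ein^\rho_\rho)'=-\tfrac12\bar R'+n(n-1)\theta\chi .
\end{gather*}
This proves \eqref{j}.

Components of $\Rm$ with exactly one radial index vanish at $g_*$, and they enter $\mathsf L^\rho_\rho$ and $\mathsf L^\top$ only quadratically. Contracting the Kronecker symbols in \eqref{GB} with the curvature of $g_*$ therefore gives
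\begin{gather*}
\alpha(\mathsf L^\rho_\rho)'=\beta K(\Ein^\rho_\rho)',\qquad\alpha\mathsf M'=\beta K\Lambda\kappa,\\
\alpha(\mathsf L^\top)'=\beta\,\frac{(n-4)K+2(K+D)}{n-2}\,Z'+\beta K\Lambda\cR' .
\end{gather*}
The tangential and radial parts of $\nabla^2\lam$ are $\mathcal N^{-1}\dot\lam\Sigma$ and $\mathcal N^{-1}\pa_\rho(\mathcal N^{-1}\dot\lam)$. Hence
\begin{align*}
(\Theta^\rho_\rho)'&=\cG\big(-\tfrac12\bar R'+n(n-1)\theta\chi\big)+n\dot\lam(\chi-\theta\Phi),\\
(\Theta^\top)'&=\cF Z'+\cG\Lambda\cR'-\dot\lam\Lambda\kappa-\big((n-1)\theta\dot\lam\Phi+2\ddot\lam\Phi+\dot\lam\dot\Phi\big).
\end{align*}
Set $\mathsf P=\cG\Lambda\kappa+\dot\lam\Phi$. On the boundary $\Pi'=\mathsf P$, because $\chi=0$ there. Using \eqref{kin}, \eqref{bg2} and $\dot\cG=\dot\lam+(n-2)\theta(\cF-\cG)$, we rewrite the tangential part as
\[
(\Theta^\top)'=\cF\,\overline{\Ein}{}'-\phi^{-n}\pa_\rho(\phi^n\mathsf P)-\cG\Lambda(\bar\nabla^2\Phi+\phi^{-2}\Phi).
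\]
On each sphere, $\Phi\mapsto\Lambda(\bar\nabla^2\Phi+\phi^{-2}\Phi)$ is the adjoint of $e\mapsto\bar R'$. Differentiate \eqref{first} and integrate by parts in $\rho$. The boundary terms cancel, and
\[
\frac12\frac{d^2}{ds^2}\Big|_{s=0}\mathcal S(g_s)=\int\Big[-\Phi(\Theta^\rho_\rho)'-\frac12\cF\langle\overline{\Ein}{}',e\rangle+\frac12\cG\Phi\bar R'-\langle\mathsf P,\kappa+\theta\Phi\rangle\Big].
\]
On substituting, the terms in $\theta\Phi\chi$ and $\theta\Phi^2$ cancel. Together with \eqref{split}, this gives \eqref{S}.
\end{proof}

We use these formulas to extend $\sS$ and $\Hess$ continuously to admissible tensors of class $H^2$.

\subsection{The sign of the Hessian}
Let $Y$ be a normalized spherical harmonic of degree $\ell$. A tensor $h$ is a \emph{scalar mode} for $Y$ if, with coefficients depending on $\rho$, the function $\Phi$ is a multiple of $Y$, the mixed part is a multiple of $dY$, and $e$ is a combination of $Y$ and $\bar\nabla^2Y$. It is \emph{nonscalar} if $\Phi=0$, the mixed part is divergence-free on each sphere, and $e=e_0+L_V\bar g$ with $e_0$ transverse and trace-free and $V$ divergence-free. By the Hodge and York decompositions on $\Sn$, every $h$ is the sum of a nonscalar tensor and of scalar modes for an orthonormal basis of harmonics. These pieces are mutually orthogonal for \eqref{S}, and they are admissible if $h$ is.

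Let $\mathscr V$ be the space of admissible $H^2$ tensors with no scalar modes of degree $0$ or $1$. Let $\mathscr C$ be the space of $\tau\in\cH$ with no harmonics of degree $0$ or $1$. Then $2\tau g_*\in\mathscr V$ for $\tau\in\mathscr C$.

\begin{lem}\label{lem:coer}
The form $\tau\mapsto\sS(2\tau g_*)$ is coercive on $\mathscr C$.
\end{lem}

\begin{proof}
The curve $(1+sa\tau)^{2/a}g_*$ shows that this form is $nI_{g_*}''(1)[\tau,\tau]$. Since $1$ attains $c_*$, it is nonnegative on functions with zero spherical means, and in particular in degree $1$. Pass conformally to the half-cylinder $[0,\infty)\times\Sn$. For a function $vY$ with $v'(0)=0$, the form $I''$ becomes
\[
\int_0^\infty\Big[(v'')^2+\big((\ell+a)^2+(\ell+a+2)^2\big)(v')^2+(\ell+a)^2(\ell+a+2)^2v^2\Big]
\]
minus terms independent of $\ell$. This is strictly increasing in $\ell$, so the form is positive definite on $\mathscr C$. It is coercive because $I''$ is a compact perturbation of $E$.
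\end{proof}

Thus for $h\in\mathscr V$ there is a unique $\tau_h\in\mathscr C$ minimizing $\sS(h+2\tau g_*)$. The map $h\mapsto\tau_h$ is bounded, linear and $O(N)$-equivariant.

\begin{thm}\label{thm:sign}
For every $h\in\mathscr V$ we have $\sS(h+2\tau_hg_*)\le0$, with strict inequality unless $\kappa=0$ on the boundary. Consequently
\[
\Hess(h+2\tau_hg_*)<0
\]
unless $W'(h)=0$ in the ball and $\kappa=0$ on its boundary.
\end{thm}

\begin{proof}
For a nonscalar tensor, $\Phi=\chi=\bar R'=j=0$ and $\overline{\Ein}{}'=\frac12(\bar\nabla^*\bar\nabla+2\phi^{-2})e_0$. So $\sS\le0$, because $\cF,\cG>0$. By orthogonality and density, the first inequality is reduced to a smooth scalar mode of degree $\ell\ge2$ that vanishes near the center. Then $\tau_h=\tau(\rho)Y$, and it is smooth by elliptic regularity. Replace $h$ by $h+2\tau_hg_*$.

\emph{Step 1: the equations of a scalar mode.} Let $\Phi,\chi,j$ now denote the coefficients of $Y$. Write $e=2\Psi Y$ plus a multiple of $\bar\nabla^2Y$, and put
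\[
m=\frac{\ell(\ell+n-1)-n}{\phi^2}\ge\frac{n+2}{\phi^2},\qquad\omega=(n-1)m\cG .
\]
We have $\bar R'=2(n-1)m\Psi Y$. The tensor $\overline{\Ein}{}'$ is divergence-free with trace $-\frac{n-2}2\bar R'$. So \eqref{S} and \eqref{j} become
\begin{gather}
\sS(h)=\int_0^{\rho_0}\Big[nj^2+n(n-1)\cG\chi^2-2n\dot\lam\Phi\chi+2\omega\Phi\Psi+f\omega\Psi^2\Big]\phi^nd\rho-\int\cG|\mathring\kappa|^2,\label{Ss}\\
nj=(n-1)m\Psi+(m-nD)\Phi-n\dot\chi-nN\theta\chi.\label{js}
\end{gather}
Define
\[
\Xi=\dot j-\theta j+(n-1)\cG\chi-\dot\lam\Phi .
\]
Adding $2\sigma(\rho)Yg_*$ to $h$ adds $(\sigma,\sigma,\dot\sigma-\theta\sigma)$ to $(\Phi,\Psi,\chi)$ and leaves $\mathring\kappa$ unchanged. Since $h$ is stationary under such variations,
\begin{equation}\label{EL}
\int_0^{\rho_0}\Big\{n\Xi(\dot\sigma-\theta\sigma)+\big[n(m-D)j-n\dot\lam\chi+\omega\Phi+(f+1)\omega\Psi\big]\sigma\Big\}\phi^nd\rho=0
\end{equation}
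whenever $\dot\sigma(\rho_0)=0$ and $\sigma$ vanishes near $0$. As $\sigma(\rho_0)$ is arbitrary, $\Xi(\rho_0)=0$.

\emph{Step 2: choice of gauge.} Adding $L_Vg_*$, with $V=\xi(\rho)Y\pa_\rho$, adds
\[
\Big(\dot\xi,\ \theta\xi,\ \Big(\frac mn-D\Big)\xi,\ \dot\lam\xi\Big)\quad\text{to}\quad(\Phi,\Psi,\chi,j).
\]
By \eqref{bg2}, it adds $\omega\xi/n$ to $\Xi$. Take $\xi=-n\Xi/\omega$. Then $V$ vanishes on the boundary by Step 1.

The field $V$ is smooth at the center. Indeed, $h=2\tau_hg_*$ there, so
\[
\phi\,\Xi Y=(\phi\pa_\rho-\dot\phi)(jY)+(n-1)\cG(\phi\pa_\rho-\dot\phi)\tau_h-\phi\dot\lam\tau_h
\]
is smooth, and $V$ is a constant multiple of $\cG^{-1}(\phi\,\Xi Y)\,\phi\pa_\rho$. Thus $L_Vg_*$ is in the kernel of $\Hess$. Since $W'(L_Vg_*)=0$, it is also in the kernel of $\sS$. We may therefore assume that $\Xi\equiv0$, without changing $\sS(h)$ or losing \eqref{EL}.

With $b$ from Lemma \ref{lem:model}, put
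\[
\eta=\chi+bj,\qquad\mathsf x=mj,\qquad\mathsf y=\omega\Psi,\qquad\mathsf z=\mathsf x+\mathsf y .
\]
The equations $\Xi=0$ and \eqref{EL} now read
\begin{equation}\label{two}
\dot\lam\Phi=\dot j-\theta j+(n-1)\cG\chi,\qquad\omega\Phi=n\dot\lam\eta-n\mathsf x-(f+1)\mathsf y .
\end{equation}

\emph{Step 3: completing squares.} In \eqref{Ss} write $nj^2=2j(nj)-nj^2$ and insert \eqref{js}. Integrate the term containing $\dot\chi$ by parts. There are no boundary terms, because $\chi(\rho_0)=0$ while $j$ and $\rho\chi$ are bounded. Using the first equation in \eqref{two} and dropping $-\cG|\mathring\kappa|^2$, we obtain
\[
\sS(h)\le\int_0^{\rho_0}(S_1+S_2)\phi^nd\rho,
\]
where
\[
S_1=-nj^2-n(n-1)\cG\chi^2-2nDj\Phi,\qquad S_2=2\Phi\mathsf z+\frac{2(n-1)\mathsf x\mathsf y+f\mathsf y^2}\omega .
\]
In $S_1$ substitute $D\Phi=b\big(\dot j-\theta j+(n-1)\cG\chi\big)$. We have
\[
-2\int_0^{\rho_0}bj(\dot j-\theta j)\phi^nd\rho=-\phi^nbj^2\Big|_{\rho_0}+\int_0^{\rho_0}\big(\dot b+(n+2)\theta b\big)j^2\phi^nd\rho .
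\]
Since $b\ge0$, \eqref{ric} gives
\[
\int_0^{\rho_0}S_1\phi^nd\rho\le-n(n-1)\int_0^{\rho_0}\cG\eta^2\phi^nd\rho .
\]
The second equation in \eqref{two} gives $\omega S_2=2n\dot\lam\eta\mathsf z-(f+2)\mathsf z^2-(2n-2-f)\mathsf x^2$. Altogether,
\begin{equation}\label{squares}
\sS(h)\le-\int_0^{\rho_0}\Big[n(n-1)^2m\cG^2\eta^2-2n\dot\lam\eta\mathsf z+(f+2)\mathsf z^2+(2n-2-f)\mathsf x^2\Big]\frac{\phi^n}\omega\,d\rho .
\end{equation}
By \eqref{bounds}, the bracket is at least
\[
n(\mathsf z-\dot\lam\eta)^2+n\Big((n-1)^2(n+2)-\frac{n(n+1)}3\Big)\frac{\cG^2\eta^2}{\phi^2}\ge0 .
\]
This proves the first inequality on all of $\mathscr V$.

\emph{Step 4: equality.} Let $h\in\mathscr V$ and $h_1=h+2\tau_hg_*$, and suppose that $\sS(h_1)=0$. The quadratic form $h\mapsto\sS(h+2\tau_hg_*)$ is nonpositive, so $h$ lies in its kernel. Since $h_1$ is also $\sS$-orthogonal to the conformal directions, $\sS(h_1,\cdot)=0$ on $\mathscr V$.

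Test this with $\zeta((\rho_0-\rho)/\delta)\,C$. Here $C$ is any smooth trace-free symmetric endomorphism field on $\Sn$, and $\zeta$ is a cutoff function with $\zeta(0)=1$. This tensor lies in $\mathscr V$ and has $\Phi=\chi=0$. By \eqref{j}, the corresponding $j$, $\bar R'$ and $\overline{\Ein}{}'$ stay bounded as $\delta\to0$. Only the term with $\mathring\kappa$ in \eqref{S} survives in the limit, and it gives $\oint\cG\langle\kappa(h_1),C\rangle=0$. So $\kappa(h_1)=0$ on the boundary. Finally, adding $2\tau_hg_*$ changes neither $W'$ nor the boundary value of $\kappa$.
\end{proof}

\section{Test functions and proofs of the main theorems}\label{sec:6}
Remove a boundary point from the ball and write $g_*=U^{2/a}|dz|^2$ on $\R^N_+$, with $U$ invariant under the rotations $O(n)$ of $x$. Then
\begin{equation}\label{U}
\pa_tU|_{t=0}=0,\qquad\nabla U(0)=0,\qquad|\pa^iU|\le C_i\langle z\rangle^{-2a-i}.
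\end{equation}
The function $s\mapsto I(sU)$ has a nondegenerate maximum at $s=1$. So for any family of metrics and functions along which the three terms of $I$ converge to those of $U$,
\begin{equation}\label{sup}
\sup_{s\ge0}I(su)=I(u)+O\big(|I'(u)u|^2\big).
\end{equation}

We choose the conformal representative $g$, a point $o\in M$, Fermi coordinates $z$ and an integer $k$ by Lemma \ref{lem:normal}. Near $o$ we have $g=\exp\bh$, where $\bh=h+O(|z|^{k+1})$ is tangential and $h$ is homogeneous of degree $k$. The construction depends on whether $k<a$.

\subsection{The local case}

\begin{prop}\label{prop:local}
If $k<a$, then $c(g)<c_*$.
\end{prop}

\begin{proof}
Regard $h$ as a field of symmetric endomorphisms on the ball. In inverted coordinates at the removed point it is homogeneous of degree $-k$. Since $2k+4<N$, it belongs to $H^2$.

A metric $\exp\bh$ with $\bh$ tangential has minimal boundary exactly when $\pa_t\tr\bh=0$ at $t=0$. This condition is linear and is preserved by radial cutoffs. In particular $h$ is admissible. By Lemma \ref{lem:normal}, $h$ transforms under $O(n)$ as the sum of a trace-free symmetric $2$-tensor and a Weyl tensor. Scalar modes of degrees $0$ and $1$ contain only the trivial and vector representations of $O(n)$. Hence $h\in\mathscr V$.

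By Lemma \ref{lem:normal} and Theorem \ref{thm:sign},
\[
\Hess(h+2\tau g_*)<0
\]
for $\tau=\tau_h$, which has zero $O(n)$-average. By density we may replace $\tau$ by a function in $C_c^\infty(\overline{\R^N_+})$, keeping this inequality, the Neumann condition and the zero average.

Extend $\bh$ to $\R^N_+$ using a radial cutoff equal to $1$ near $0$, and put $\bh_\var(z)=\bh(\var z)$. These tensors are uniformly bounded and
\[
|\pa^i\bh_\var|\le C\var^k\langle z\rangle^{k-i}\quad(i\le2).
\]
Moreover $\var^{-k}\bh_\var\to h$, locally smoothly and in $H^2(g_*)$. For $0\le s\le1$ consider
\[
F_\var(s)=I_{\exp(s\bh_\var)}\big(U(1+sa\var^k\tau)\big)=\frac{a^2}{2n}\cA\Big(\big(U(1+sa\var^k\tau)\big)^{2/a}\exp(s\bh_\var)\Big).
\]
The metrics on the right are smooth on the closed ball and have minimal boundary. Thus $F_\var(0)=c_*$, and $F_\var'(0)=0$ by Lemma \ref{lem:crit}.

By \eqref{energy} and \eqref{U}, the interior and boundary integrands of $\var^{-2k}F_\var''(s)$ are bounded by $C\langle z\rangle^{2k-4a-4}$ and $C\langle z\rangle^{2k-4a-3}$. Both bounds are integrable, since $k<a$. The pointwise limits of the integrands do not depend on $s$, and at $s=0$ we have $\var^{-2k}F''_\var(0)=\frac{a^2}n\Hess(\var^{-k}\bh_\var+2\tau g_*)$. Taylor's formula and dominated convergence give
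\[
F_\var(1)=c_*+\frac{a^2}{2n}\var^{2k}\Hess(h+2\tau g_*)+o(\var^{2k}).
\]

Let $u_\var=U(1+a\var^k\tau)$. In the same way, $\var^{-k}I'_{\exp\bh_\var}(u_\var)u_\var$ converges to an $O(n)$-invariant linear functional of $(h,\tau)$. This limit is zero, because $h$ and $\tau$ have zero average.

Finally, cut off $u_\var$ radially at $|z|\sim\delta/\var$, with $\delta$ small and fixed. Each term of $I$ changes by $O(\var^{2a})=o(\var^{2k})$. After rescaling we have a function in $\cH$ supported near $o$, and \eqref{sup} gives $c(g)<c_*$ for small $\var$.
\end{proof}

\subsection{The global case}
As in \cite{HR,GM,HY2}, the gain now comes from the Ricci curvature of the scalar-flat blow-up. We use that metric directly, so the Green function of $P$ is not needed.

\begin{prop}\label{prop:global}
Under hypothesis \textup{(a)} of Theorem \ref{thm:C}, if $k\ge a$, then $c(g)<c_*$.
\end{prop}

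\begin{proof}
Here $2\le k<N-2=2a+2$. Let $G$ be the Neumann Green function of the conformal Laplacian with pole $o$. The function $|z|^{2-N}$ satisfies the Neumann condition, and its conformal Laplacian is $O(|z|^{k-N})$. The standard convolution and Schauder estimates give, after normalization, $G=|z|^{2-N}(1+O(|z|^k))$, with the corresponding bounds on derivatives.

The metric $\hat g=G^{4/(N-2)}g$ on $\hat X=X\setminus\{o\}$ is scalar-flat and has totally geodesic boundary. Its double is of class $C^2$ and has one end. In the coordinates $y=z/|z|^2$,
\[
\hat g=|dy|^2+\hat h,\qquad|\pa^i\hat h|\le C|y|^{-k-i}\quad(i\le2).
\]
By reflection symmetry,
\begin{equation}\label{refl}
\hat h_{iN}=0,\qquad\pa_N\hat h_{ij}=0\qquad\text{on }\{y_N=0\},\quad i,j\le n .
\end{equation}

\emph{Step 1: the integral $\mathfrak m=\int_{\hat X}|A_{\hat g}|^2$ is positive, and it is infinite if $k=a$.} If $\mathfrak m=0$, the double is complete, Ricci-flat and has asymptotic volume ratio $1$. It is smooth in harmonic coordinates, so it is Euclidean space by Bishop--Gromov rigidity. The reflection then fixes a hyperplane, and $\hat X$ is a flat half-space. By Liouville's theorem in a conformal chart at $o$, this identification extends to a conformal equivalence of $X$ with the hemisphere. That case is excluded.

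Let $k=a$, so that $2k+4=N$. Since $W'(h)\neq0$, we have $|W_{\hat g}|\ge c|y|^{-k-2}$ for large $y$ in an open cone. So $\Rm_{\hat g}\notin L^2$. For compactly supported $C^2$ tensors on $\R^N$, Plancherel's theorem gives $\|\Rm'\|_2^2=4\|\Ric'\|_2^2-\|R'\|_2^2$. Apply this to $\hat h$ on the doubled end, cut off at $|y|\sim L$. The cutoff errors are bounded in $L^2$ independently of $L$, and the nonlinear curvature terms are $O(|y|^{-2k-2})$. Hence $\Ric_{\hat g}\in L^2$ would imply $\Rm_{\hat g}\in L^2$. Thus $\mathfrak m=\infty$.

\emph{Step 2: the test function.} Fix a compactly supported cutoff $\zeta$ on $\hat X$ that is radial in $y$ and equals $1$ on a large compact set containing the complement of the coordinate end. For $L\to\infty$ put
\[
U_L(y)=L^{-a}U(y/L),\qquad u_L=(1-\zeta)U_L+\zeta\,U_L(0).
\]
Then $G^{a/(a+1)}u_L\in\cH$, so we may compute with $(\hat g,u_L)$. Let $I^\flat$ be the functional obtained from $I$ by deleting the term $a\int(\frac N2J^2-2|A|^2)u^2$ from \eqref{energy}. Then
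\begin{equation}\label{gain}
I_{\hat g}(u_L)=I^\flat_{\hat g}(u_L)-a\int|A_{\hat g}|^2u_L^2 .
\end{equation}

On $\R^N_+$ let $g_s=|dy|^2+s(1-\zeta)\hat h$ and $F_L(s)=I^\flat_{g_s}(U_L)$, for $0\le s\le1$. By \eqref{refl}, each $g_s$ has totally geodesic boundary, with normal parallel to $\pa_N$. So every term of $I^\flat$ that is quadratic in $u$ contains a derivative of $u$. Since $\nabla U(0)=0$, a fixed compact set contributes $O(L^{-2a-2})$. Hence
\[
I^\flat_{\hat g}(u_L)=F_L(1)+O(L^{-2a-2}).
\]
Put $\varpi(r)=\min\{r^2,r^{-4a}\}$. By \eqref{U}, for $i=1,2$ the interior integrand of $F_L^{(i)}(s)$ is bounded by $CL^{-2a}\langle y\rangle^{-ik-4}\varpi(\langle y\rangle/L)$. The boundary integrand has the same bound with $3$ in place of $4$. Therefore
\begin{equation}\label{FL}
|F_L^{(i)}(s)|\le CL^{-2a}\int_1^\infty r^{2a-ik-1}\varpi(r/L)\,dr .
\end{equation}

We have $F_L(0)=c_*$. The deleted term is quadratic in the curvature, so $I^\flat$ and $I$ have the same first variation at the flat metric. By Lemma \ref{lem:crit}, this variation vanishes on radial truncations of $(1-\zeta)\hat h$. Dominated convergence gives $F_L'(0)=0$. Now \eqref{FL} with $i=2$ shows that
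\[
L^{2a}\big(I^\flat_{\hat g}(u_L)-c_*\big)=\begin{cases}o(1),&k>a,\\O(1),&k=a.\end{cases}
\]

The bound \eqref{FL} with $i=1$ holds for each term of $I^\flat$ separately, and its right side is $O(L^{-k})$ because $k<2a+2$. Also $\int|A_{\hat g}|^2u_L^2=O(L^{-2a}\log L)$. Hence $|I_{\hat g}'(u_L)u_L|^2=O(L^{-2k})+o(L^{-2a})$. By \eqref{sup}, \eqref{gain} and Fatou's lemma,
\[
\limsup_{L\to\infty}L^{2a}\Big(\sup_{s\geq 0}I_{\hat g}(su_L)-c_*\Big)\le\begin{cases}-aU(0)^2\mathfrak m,&k>a,\\C-aU(0)^2\mathfrak m,&k=a.\end{cases}
\]
By Step 1, the right side is negative in both cases.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem \ref{thm:C}]
In case (a), one of Propositions \ref{prop:local} and \ref{prop:global} applies. In case (b), $k=1<a$ and Proposition \ref{prop:local} applies.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B} and Corollary \ref{cor:Case}]
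In Theorem \ref{thm:A}, (iii) plainly implies (ii). Proposition \ref{prop:MP}(2) shows that (ii) implies (i), and it gives the assertion on scalar curvature. If (i) holds, so does (P), by Proposition \ref{prop:MP}(1). Theorem \ref{thm:C} and Proposition \ref{prop:exist} then give (iii). The same two results prove Theorem \ref{thm:B}. When $Q_0=0$, $\sup_sI_g(su)$ is an increasing function of $E(u)/\|u\|_{L^q(M)}^2$. So a multiple of the least energy solution attains $Y_{4,1}$.
\end{proof}

\appendix
\section{Technical lemmas}\label{app}
We are free to choose the concentration point, and this leaves very few Taylor polynomials to consider.

\begin{lem}\label{lem:normal}
After a conformal change preserving $H=0$, there are a point $o\in M$, Fermi coordinates $z=(x,t)$ centered at $o$, and an integer $1\le k<N-2$ with the following properties. We have $g=\exp\bh$ with $\bh$ tangential, and $\bh=h+O(|z|^{k+1})$ with $h$ a homogeneous polynomial of degree $k$. Moreover:
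\begin{enumerate}
\item[(1)] If $M$ is not umbilic, then $k=1$ and $h=tS$, where $S\ne0$ is constant and trace-free.
\item[(2)] If $M$ is umbilic, then $k\ge2$. Either $k>a$, or the linearized Weyl tensor $W'(h)$ is nonzero and
\[
h_{ij}=t^kS_{ij}+\mathcal W_{iljm}x^lx^m .
\]
Here $S$ is constant and trace-free, and $\mathcal W$ is an algebraic Weyl tensor on $\R^n$ that vanishes unless $k=2$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (1), choose $o$ with $\pi(o)\ne0$; then $S=-2\pi(o)$. Suppose now that $\pi\equiv0$.

Assume first that the Weyl tensor $\bar W$ of $M$ is nonzero at some point $o$. A conformal factor whose logarithm is a quadratic form in $x$ plus a multiple of $t^2$ makes $\overline{\Ric}$ and $\Ric(\nu,\nu)$ vanish at $o$. In the new Fermi coordinates,
\[
\bh_{ij}=-t^2R_{\nu i\nu j}(o)-\tfrac13\bar W_{iljm}(o)x^lx^m+O(|z|^3).
\]
Take $k=2$. Then $W'(h)=W(o)$, which is nonzero by the Gauss equation.

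Otherwise $M$ is locally conformally flat, since $n\ge4$. Make it flat near some point, keeping $H=0$. Then $\bh=t^kS(x)+O(t^{k+1})$ on a boundary patch, with $k=2$. Suppose that such an expansion holds for some $k\ge2$. If $k>a$, stop. If not, multiply $g$ near the patch by $\exp(-t^k\tr S/n)$. The Fermi coordinates change by $O(t^{k+1})$, and $S$ is replaced by its trace-free part. If this vanishes identically, pass to $k+1$. If it does not, choose $o$ with $S(o)\ne0$ and stop; then
\[
W'(h)_{titj}=-\frac{n-2}{2(n-1)}\,k(k-1)\,t^{k-2}S_{ij}(o)\not\equiv0 .
\]
The process ends with $k\le\max\{2,a+1\}<N-2$.
\end{proof}

When $E$ is positive definite, the regular elliptic problem $(P,\pa_\nu,B)$ has a Green function $G_g$. By Krasovski\u\i's estimates \cite{K},
\begin{equation}\label{Kr}
|\nabla^iG_g(x,y)|\le C\,d(x,y)^{4-N-i},\qquad i=0,1,
\end{equation}
with $C$ locally uniform in $g$.

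\begin{lem}\label{lem:reg}
If $E$ is positive definite, every critical point $u\in\cH$ of $I_g$ is continuous on $X$. If it is positive, it is smooth.
\end{lem}

\begin{proof}
We have $u=\int G_gV_0u+\oint G_gV_1u$, where $V_0=aQ_0|u|^{p-2}\in L^{N/4}(X)$ and $V_1=aT_0|u|^{q-2}\in L^{n/3}(M)$. For $1/a\le r<\infty$, let $Z_r=L^{Nr}(X)\oplus L^{nr}(M)$. By \eqref{Kr}, the Hardy--Littlewood--Sobolev inequality, its trace form and duality, the operator
\[
(w_0,w_1)\mapsto\int G_gV_0w_0+\oint G_gV_1w_1
\]
has norm at most $C_r(\|V_0\|_{N/4}+\|V_1\|_{n/3})$ on $Z_r$. Restricting $V_0,V_1$ to $\{|u|>L\}$, with $L$ large, gives a contraction on both $Z_{1/a}$ and $Z_r$. The set $\{|u|\le L\}$ contributes a bounded function. Since $u\in Z_{1/a}$, it follows that $u\in Z_r$ for every $r$. Then \eqref{Kr} gives $u\in C^1(X)$, and standard elliptic regularity gives the rest.
\end{proof}

The last lemma shows that Theorem \ref{thm:B} applies to open sets of metrics. The blow-up argument is of the type used by Grunau and Robert \cite{GR}.

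\begin{lem}\label{lem:open}
Let $g$ satisfy the hypotheses of Theorem \ref{thm:A} and condition \textup{(i)}. Then every metric with minimal boundary that is sufficiently close to $g$ in $C^\infty$ satisfies \textup{(P)}.
\end{lem}

\begin{proof}
Let $g_i\to g$. After diffeomorphisms close to the identity, the normals agree, and then $E_{g_i}$ is coercive for large $i$. Suppose that $G_{g_i}(x_i,y_i)\le0$ with $x_i\neq y_i$. By \eqref{lower}, $G_g\ge c_0$, so $r_i=d(x_i,y_i)\to0$. Rescale $r_i^{N-4}G_{g_i}(x_i,\cdot)$ at scale $r_i$. By \eqref{Kr}, a subsequence converges to a decaying Green function of $\Delta^2$, either on $\R^N$ or on $\R^N_+$ with $\pa_tG=\pa_t\Delta G=0$. By even reflection and Liouville's theorem, the limit is a sum of one or two fundamental solutions. It is therefore positive, a contradiction.
\end{proof}

\end{document}
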